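# Proof of the conjectures of Patterson and Chinta–Friedberg–Hoffstein on the quartic and sextic theta functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Patterson's 1984 conjecture that the square of the coefficient of the quartic theta function at a prime is twice a quartic Gauss sum. We also prove the Chinta–Friedberg–Hoffstein conjecture, which expresses the coefficients of the sextic theta function at squares through cubic Gauss sums. Both results hold over every number field containing the relevant roots of unity, with factors at the bad places that depend only on congruence classes.

## 1. Introduction

### 1.1. The problem and previous work

The metaplectic Casselman–Shalika formula [KP, CO, Mc] computes the unramified local Whittaker functions of a covering group. Local Whittaker functionals are not unique, so the formula does not say which functional a given automorphic form selects.

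The basic instance is Kubota's theta function on the $N$-fold cover of $SL_2$. Its coefficients $\tau_N(m)$ are residues of Dirichlet series of normalized $N$-th order Gauss sums $g_N$. Patterson [P1] determined them for $N=3$. For $N\ge4$, local theory leaves even the coefficient at a prime $\pi$ undetermined. Two conjectures go further. Ignoring bad primes, they read

$$\sum \frac{\tau_4(m)^2}{|m|^{s}}=\zeta(4s-1)\Big(\sum \frac{\overline{g_4(c)}}{|c|^{s}}\Big)^2,\qquad 
\sum \frac{\tau_6(m^2)}{|m|^{s}}=\zeta(3s-\tfrac12)\Big(\sum \frac{g_3(c)}{|c|^{s}}\Big)^2 .$$

The first is due to Patterson [P2] and was refined by Eckhardt and Patterson [EP]. The second is due to Chinta, Friedberg and Hoffstein [CFH]. The known Hecke relations reduce each to its terms with $m$ squarefree; see [BH, §1]. At primes they say $\tau_4(\pi)^2=2\overline{g_4(\pi)}$ and $\tau_6(\pi^2)=2g_3(\pi)$.

The previous results are as follows.

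- Both conjectures are known over rational function fields [Ho, CFH], and have been studied numerically over number fields [EP, BH].
- Suzuki [Su] evaluated $\tau_4$ at squares. He also obtained results on the argument of the remaining coefficients, but not on their modulus.
- Friedberg and Ginzburg [FG2] constructed functions by descent that satisfy the conjectured relations at a positive density of primes. They could not identify these functions with the theta functions.

The quartic statement is still recorded as a conjecture in [dFDH]. The standard estimate at a prime is the convexity bound $\tau_4(\pi)\ll|\pi|^{1/4+\epsilon}$; see [DDHL].

### 1.2. Results

Let $N\in\{3,4,6\}$ and let $F\supset\mu_N$ be a number field with adele ring $\mathbb A$. Fix a nontrivial character $\psi$ of $\mathbb A/F$. Fix a finite set $S$ of places, containing the archimedean places and those dividing $2N$. We assume that the ring $O$ of $S$-integers is principal and that $\psi_v$ has conductor $O_v$ for $v\notin S$. A subscript $S$ denotes a product over $S$, and $|\cdot|$ is the module.

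Let $(\,,)_{N,v}$ be the Hilbert symbol, viewed in $\mathbb C^\times$ through a fixed embedding. For $N=6$ we fix the cubic symbol by $(\,,)_6=(\,,)_3(\,,)_2$. Put

$$\Big(\frac dc\Big)_N=\prod_{v\mid c}(c,d)_{N,v},\qquad g_N(m,c)=|c|^{-1/2}\sum_{d\in (O/c)^\times}\Big(\frac dc\Big)_N\psi_S\Big(\frac{md}c\Big),\qquad g_N(c)=g_N(1,c).$$

Let $\gamma_v(a)$ be the Weil index of $p\mapsto\psi_v(ap^2)$, and put $\xi_a(t)=\gamma(at)/\gamma(a)$. Set $\varepsilon=\xi_1$ if $N=6$, and $\varepsilon=1$ otherwise. Set $j=2$ if $N=4$, and $j=3$ otherwise.

Let $\mathcal M_N$ be the finite-dimensional space of functions $\Psi$ on $F_S^\times$ such that

$$\Psi(uc)=(c,u)_{N,S}\Psi(c)\quad(u\in O^\times),\qquad \Psi(tc)=(c,t)_{N,S}\,\overline{\varepsilon(t)}\,\Psi(c)\quad(t\in F_S^{\times j}).$$

The second condition singles out one irreducible theta representation. Its coefficients are

$$\tau_N(m,\Psi)=|m|^{1/2N}\operatorname*{Res}_{s=1/N}\sum_{0\ne c\in O/O^\times}\frac{g_N(m,c)\Psi(c)}{|c|^{1/2+s}}\qquad(0\neq m\in O).$$

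Suppose that $i\in F$ and that $m\in O$ is squarefree, with $\omega(m)$ prime factors. For $v\mid m$, the index $\gamma_v(m)=\pm1$ is a normalized quadratic Gauss sum. Put

$$r(m)=\prod_{v\mid m}(1+\gamma_v(m))\in\{0,2^{\omega(m)}\}.$$

**Theorem A.** For each $\Psi\in\mathcal M_4$ there is a function $C_\Psi$ on the finite group $F_S^\times/F_S^{\times4}$ such that, for all squarefree $m\in O$,

$$\tau_4(m,\Psi)^2=C_\Psi(m)\,r(m)\,\overline{g_4(m)}.$$

In particular, $\tau_4(\pi,\Psi)^2=2\,\overline{g_4(\pi)}\,\tau_4(1,\Psi)^2$ for every prime $\pi\in O\cap F_S^{\times4}$.

**Theorem B.** For each $\Psi\in\mathcal M_6$ there is a function $\beta_\Psi$ on $(F_S^\times/F_S^{\times6})^2$ such that, for all squarefree $m\in O$,

$$\tau_6(m^2,\Psi)=\sum_{m=dd'}\beta_\Psi(d,d')\,g_3(d)\,g_3(d').$$

Here $d$ runs over any set of representatives of the divisors of $m$ modulo units. In particular, $\tau_6(\pi^2,\Psi)=2g_3(\pi)\,\tau_6(1,\Psi)$ for every prime $\pi\in O\cap F_S^{\times6}$.

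With the Hecke relations (1) below, Theorem A gives the Ramanujan-type bound $\tau_4(m,\Psi)\ll_\Psi 2^{\omega(m)/2}$ for all $m$ free of fourth powers.

The classical case is $F=\mathbb Q(i)$, $\lambda=1+i$, $S=\{\lambda,\infty\}$ and $\psi_\infty(z)=e^{2\pi i(z+\bar z)}$. The Dirichlet series then runs over $c\equiv1\pmod{\lambda^3}$, and $\Psi$ is any function of $c$ modulo $\lambda^5$.

**Corollary C.** In the classical case, let $m$ be squarefree. The functional $\tau_4(m,\cdot)$ is nonzero if and only if $r(m)\ne0$. If $m\equiv1\pmod{\lambda^7}$, then

$$\tau_4(m,\Psi)^2=\tau_4(1,\Psi)^2\sum_{\substack{m=c_1c_2\\ c_1,c_2\equiv1\ (\lambda^3)}}\overline{g_4(c_1)}\;\overline{g_4(c_2)}.$$

We do not evaluate the finitely many constants $C_\Psi$ and $\beta_\Psi$ in closed form. We also do not determine the sign of $\tau_4(\pi)$ or the value of $\tau_6(\pi)$, about which the two conjectured identities say nothing.

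### 1.3. Method

For $n=3,4$, the theta function on the $n$-fold cover of $Sp_4$ has Fourier coefficients indexed by binary quadratic forms. We show that the even part of its $a$-th Fourier–Jacobi coefficient is $\tau_n(a)$ times a theta function on $SL_2$. We then let $a$ vary and compare equivalent forms. The equivalence $ax^2+2xy\simeq2xy$ evaluates $|\tau_4(a)|^2$ and $\tau_3(a)\tau_6(a^2)$. The equivalence $ax^2+by^2\simeq bx^2+ay^2$ gives the argument of $\tau_4(a)^2$.

Descent from the cubic cover of $Sp_4$ is due to Friedberg and Ginzburg [FG2]. The quartic cover of $Sp_{2r}$, and the link between its Fourier coefficients and double covers of general linear groups, were studied by Leslie [Le]. The new steps are the identification of the even part of the descent and the comparison of different indices $a$.

## 2. Preliminaries

We use Matsumoto's covers, and all functions on them are genuine. In the cover of $SL_2$, let $x(t)$ and $y(t)$ be the canonical lifts of the upper and lower unipotent matrices. Put $w(t)=x(t)y(-1/t)x(t)$ and $h(t)=w(t)w(1)^{-1}$. Then $h(t)h(t')=(t,t')h(tt')$.

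Rational points, and the product $K=\prod_{v\notin S}K_v$ of the groups of integral points, are lifted through the root groups. We write $g=g_Sg^S$ for the components in and outside $S$. Groups act on functions by right translation. For a functional $\ell$, we write $\ell g$ for $\ell\circ g$.

We use the product formula for $\gamma$ and the identities

$$\xi_a(t)=\xi_1(t)(a,t)_2,\qquad \xi_{-a}=\overline{\xi_a},\qquad \xi_a(t)\xi_a(t')=(t,t')_2\,\xi_a(tt').$$

### 2.1. Theta functions on $SL_2$

On the $N$-fold cover, put $z(t)=\overline{\varepsilon(t)}h(t)$ for $t\in\mathbb A^{\times j}$. This is a homomorphism, and its image together with the scalars is the centre of the covering torus. Put

$$W_m(f)=\int_{F\backslash\mathbb A}f(x(u))\psi(-mu)\,du.$$

Let $\theta_N$ be the space of smooth automorphic functions of uniform moderate growth that are orthogonal to cusp forms and satisfy

$$W_0(z(t)gf)=|t|^{1-1/N}W_0(gf)\quad\text{for all } t,g.$$

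The following facts are standard [KP, MW].

- The representation $\theta_N$ is irreducible. It is generated by the residues at $s=1/N$ of the Eisenstein series with character $z(t)\mapsto|t|^{1+s}$.
- For $v\notin S$, its local component is spherical. It is the unique irreducible subrepresentation of the principal series with unnormalized character $z(t)\mapsto|t|^{1-1/N}$.
- The Jacquet module of this component is irreducible of dimension $j$, and $h(O_v^\times)$ acts on it by $j$ distinct characters.

Put $V_N=\theta_N^K$, an irreducible admissible representation of $\widetilde{SL}_2(F_S)$. Since $O$ is principal, $f\in V_N$ is determined by the function $g\mapsto W_0(gf)$ on that group.

Fix a *base point* $e\in F_S^\times$. For $m\in O$ of the form $m=e\sigma^2$ with $\sigma\in F_S^{\times j}$, define a functional on $V_N$ by

$$\ell_m=|\sigma|\,W_m\,z(\sigma)^{-1}.$$

Each $z(-1)_v$ acts trivially, so the choice of $\sigma$ does not matter.

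**Lemma 1.** For fixed $e$, the functionals $\ell_m$ on $V_N$ satisfy exactly the same linear relations as the functionals $\tau_N(m,\cdot)$ on $\mathcal M_N$.

*Proof.* Let $\mathbf f_s$ be a $K$-fixed section. For coprime $c,d$ and $v\mid c$, we have $w(1)^{-1}x(d/c)\in(c,d)_v\,x(F_v)h(c)K_v$. Unfolding the Eisenstein series therefore gives

$$\ell_m(\operatorname{Eis}\mathbf f_s)=|m/e|^{s/2}\sum_c\frac{g_N(m,c)\Psi_s(c)}{|c|^{1/2+s}},$$

where

$$\Psi_s(c)=|c|^{1+s}\int_{F_S}\mathbf f_s\big(h(c)_S^{-1}w(1)_S^{-1}x(u)\big)\psi_S(-eu)\,du .$$

The function $\Psi_s$ lies in $\mathcal M_N$ and is holomorphic for $\operatorname{Re}s>0$. Take residues at $s=1/N$. The residues are dense in $V_N$. Every element of $\mathcal M_N$ occurs as $\Psi_{1/N}$, as one sees from sections supported on the open Bruhat cell. ∎

We quote the periodicity theorem and the Hecke relations for $N=3,4$ ([P1, KP, Su, EP]; see also [BH, §1]):

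$$\begin{aligned}
\tau_N(mc^N,\Psi)&=|c|^{1/2}\tau_N(m,\Psi),\\
\tau_N(m\pi^{N-1},\Psi)&=0&&(\pi\nmid m\text{ prime}),\\
\tau_N(mc^{N-2},\Psi)&=\overline{g_N(m,c)}\,\tau_N(m,\Psi_c)&&(c\text{ squarefree and prime to }m).
\end{aligned}\tag{1}$$

Here $\Psi\mapsto\Psi_c$ is an automorphism of $\mathcal M_N$ that depends only on $c$ modulo $F_S^{\times N}$.

Some $\tau_N(m,\cdot)$ is nonzero. Otherwise every $f\in V_N$ would be left invariant under $x(\mathbb A)$, and hence under $y(\mathbb A)$, which is impossible for a nonzero genuine function. By (1), it follows that $\tau_3(1,\cdot)\ne0$ and that $\tau_4(m,\cdot)\neq0$ for some squarefree $m$.

**Lemma 2.** Let $N\in\{4,6\}$. No cuspidal representation $\rho$ of $\widetilde{SL}_2(\mathbb A)$ has the central character of $\theta_N$ and satisfies $\rho_v\cong\theta_{N,v}$ for almost all $v$.

*Proof.* Embed our group in the untwisted Kazhdan–Patterson cover of $GL_2(\mathbb A)$. The centre of its torus lies over the $N$-th powers. Let $\chi_0$ be the genuine character $\operatorname{diag}(t_1,t_2)\mapsto|t_1/t_2|^{(N-1)/2N}$ of this centre.

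We use the following theorem of Flicker [Fl], which is also the case $\chi=1$ of [FG1, Theorem 1]: *no cuspidal representation of $\widetilde{GL}_2(\mathbb A)$ is, at almost all $v$, the unramified subrepresentation of the unnormalized induction of $\chi_{0,v}$.*

Let $Z$ be the preimage of the scalar matrices with entries in $\mathbb A^{\times j}$. Then $G^0=Z\cdot\widetilde{SL}_2(\mathbb A)$ consists of the elements with determinant in $\mathbb A^{\times N}$, and $Z$ is central in $G^0$.

The characters $\chi_0$ and $z(t)\mapsto|t|^{1-1/N}$ agree where both are defined. They therefore define a character of the product of their domains. This product contains $Z$, because

$$\operatorname{diag}(t^j,t^j)=\operatorname{diag}(t^{-j},t^j)\operatorname{diag}(t^N,1).$$

The resulting character $\eta$ of $Z$ is unitary and trivial on rational points. On $Z\cap\widetilde{SL}_2(\mathbb A)$ it is the central character of $\theta_N$.

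Thus $\rho\boxtimes\eta$ is a cuspidal representation of $G^0$. The subgroup $GL_2(F)G^0$ is closed and normal, with compact quotient. Decomposing the induced representation gives a cuspidal representation $\Pi$ of $\widetilde{GL}_2(\mathbb A)$ whose restriction to $G^0$ pairs nontrivially with $\rho\boxtimes\eta$. For almost all $v$, the character $\chi_{0,v}$ then occurs in the Jacquet module of $\Pi_v$. By Frobenius reciprocity, this contradicts Flicker's theorem. ∎

### 2.2. Theta functions on $Sp_4$

From now on $(n,j)=(4,2)$ or $(3,3)$, and $k=2j$. Note that

$$\tfrac12+\tfrac1n=1-\tfrac1k.$$

The product $(\,,)_n(\,,)_2$ is a Hilbert symbol of order $k$. We write $\theta,V,W_m,\ell_m$ for the objects of §2.1 attached to $(\,,)_n$. We write $\theta',V',W'_m,\ell'_m$ for those attached to $(\,,)_n(\,,)_2$. For $n=4$ the two symbols are complex conjugate, so

$$\theta'=\bar\theta,\qquad \ell'_m=\overline{\ell_{-m}}.\tag{2}$$

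Consider the $n$-fold cover of $Sp_4$. Let $\iota_1,\iota_2$ be the commuting embeddings of $\widetilde{SL}_2$ along the long roots $2e_1,2e_2$. Let $\iota_0$ lift $A\mapsto\operatorname{diag}(A,{}^tA^{-1})$. It belongs to the short root $e_1-e_2$, and its source has symbol $(\,,)_n^2$.

Write $x_i,y_i,h_i,w_i$ for the images of $x,y,h,w(1)$ under $\iota_i$. Steinberg's relations show that $w_0$ interchanges $\iota_1$ and $\iota_2$, and that

$$h_0(t)=h_2(t)^{-1}h_1(t),\qquad w_2h_0(t)w_2^{-1}=h_0(t)h_2(t^2).$$

The centre of the covering torus consists of the scalar multiples of the elements $h_1(t_1)h_2(t_2)$ with $t_1,t_2\in\mathbb A^{\times j}$. Let $\Theta$ be the space of smooth vectors in the residual representation of the Borel Eisenstein series at the normalized character $|t_1|^{1-1/n}|t_2|^{1/n}$. We use two known facts; see [FG2, §3] for $n=3$, [Le] for $n=4$, and [Ga].

**(Θ1)** The representation $\Theta=\otimes_v\Theta_v$ is irreducible and $\Theta^K\neq0$. Its Borel constant terms transform under the centre of the torus by $|t_1|^{1+1/n}|t_2|^{1-1/n}$. For $v\notin S$, the Borel Jacquet module of $\Theta_v$ is irreducible with this central character. Hence all Jacquet modules of $\Theta_v$ are irreducible.

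**(Θ2)** For $v\notin S$, the representation $\Theta_v$ has no Whittaker functional for a generic character whose coefficient on the long simple root is a unit. Hence all global Whittaker coefficients of $\Theta$ vanish.

Here is a direct check of (Θ2). By [Ga, Theorem 1.1], a Whittaker functional requires a free Weyl orbit in $(\mathbb Z+\frac12)^2$ modulo a certain lattice. For $n=3$ the lattice is $3\mathbb Z^2$, and signed permutations have no free orbit on $\mathbb F_3^2$. For $n=4$ it is generated by $(2,\pm2)$. Either the sum or the difference of two half-integers is even, so again no orbit is free.

Let $U$ be the group of matrices $u(X)=\left(\begin{smallmatrix}1&X\\0&1\end{smallmatrix}\right)$ with $X=(X_{il})$ symmetric. Put

$$B_T(\Phi)=\int_{U(F)\backslash U(\mathbb A)}\Phi(u(X))\psi(-\operatorname{tr}TX)\,dX,\qquad B_{a,b}=B_{\operatorname{diag}(a,b)}.$$

For $A\in SL_2(F)$ we have $B_T\,\iota_0(A)=B_{{}^tATA}$.

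Let $J\Phi$ be the constant term of $\Phi$ along the roots $e_2-e_1$, $e_1+e_2$, $2e_2$, restricted to the image of $\iota_1$. By (Θ1), $J$ maps $\Theta$ to $\theta$. The subspace $J(\Theta^K)$ of $V$ is nonzero and invariant, hence dense. Moreover,

$$Jh_2(t)=|t|^{1+1/n}J\quad(t\in\mathbb A^{\times j}),\qquad B_{a,0}=W_aJ\quad(a\in F^\times).\tag{3}$$

The first identity follows from (Θ1). For the second, expand $B_{a,0}$ along $y_0$. The nonconstant terms are Whittaker coefficients, so they vanish.

Finally, put

$$E=\prod_{v\in S}\tfrac12\big(1+h_2(-1)_v\big).$$

The central element $h_1(-1)_vh_2(-1)_v$ acts trivially on $\Theta$ by (Θ1). So $E$ commutes with $w_0$, as well as with the torus.

## 3. Fourier–Jacobi coefficients are theta functions

Let $H$ be the Heisenberg group with roots $e_1-e_2$, $e_1+e_2$, $2e_1$. It is normalized by $\iota_2(SL_2)$. The Weil representation $\omega_a$ acts on Schwartz functions by

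$$\begin{aligned}
\omega_a(x_0(p'))\phi(p)&=\phi(p+p'),\\
\omega_a(u(X))\phi(p)&=\psi\big(a(X_{11}+2pX_{12}+p^2X_{22})\big)\phi(p),\\
\omega_a(h(t))\phi(p)&=\xi_a(t)|t|^{1/2}\phi(tp).
\end{aligned}$$

Put $\Phi*\phi=\int\overline{\phi(p)}\,x_0(p)\Phi\,dp$, where the integral is over the domain of $\phi$. A change of variable gives

$$h_2(t)\Phi*\omega_a(h(t))\phi=\overline{\xi_a(t)}\,|t|^{-1/2}\,h_2(t)(\Phi*\phi).\tag{4}$$

The $k$-fold cover of $SL_2$ acts on $\Theta\otimes\overline{\omega_a}$ through $\iota_2\otimes\overline{\omega_a}$. Put $\delta=\operatorname{diag}((-a)^j,1)$ and $g^\delta=\delta^{-1}g\delta$. This automorphism lifts to the $k$-fold cover through the root groups, and

$$h(t)^\delta=(-a,t)_2\,h(t).\tag{5}$$

**Proposition 3.** Let $a\in O$ be squarefree, $\Phi\in\Theta^K$ and $\phi\in\mathcal S(F_S)$. There is $f_0\in V'$ such that

$$W'_0(g^\delta f_0)=W_aJ\big(\iota_2(g)\Phi*\omega_a(g)\phi\big)\qquad\big(g\in\widetilde{SL}_2(F_S)\big),\tag{6}$$

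and such that, for all $b\in a^{-1}O$,

$$W'_{(-a)^jb}(f_0)=\sum_{\substack{\mu\in O/a\\ b+\mu^2/a\in O}}B_{a,b}\;x_0(\mu/a)^S\,E\,(\Phi*\phi).\tag{7}$$

*Proof.* **Step 1: construction.** Let $\phi_a$ be the product of $\phi$ and the characteristic function of $\prod_{v\notin S}a^{-1}O_v$. Consider the automorphic function

$$g\longmapsto\int_{H(F)\backslash H(\mathbb A)}\Phi(u\,\iota_2(g))\sum_{p\in F}\overline{\omega_a(ug)\phi_a(p)}\,du$$

on the $k$-fold cover. It is smooth and of uniform moderate growth. For $p\in F$, the functional $B_{a,b}x_0(p)$ is the coefficient indexed by $\left(\begin{smallmatrix}a&ap\\ap&b+ap^2\end{smallmatrix}\right)$. Unfolding the sum over $p$ therefore shows that the $b$-th Fourier coefficient of this function is $B_{a,b}(\Phi*\phi_a)$.

For $v\in S$, consider the involution that applies $h_2(-1)_v$ to $\Phi$ and changes the sign of the $v$-variable of $\phi$. Average our function over the group generated by these involutions, and call the result $f$. Then

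$$W'_b(f)=B_{a,b}E(\Phi*\phi_a),\tag{8}$$

and $h(-1)_v$ acts on $f$ by $\overline{\xi_{a,v}(-1)}$ for every place $v$.

**Step 2: $f$ is a theta function.** For $f_0\in\theta'$ put $f_0^\delta(g)=f_0(g^\delta)$, and let $\theta'^\delta$ be the space of these functions. By (5), it consists of the functions orthogonal to cusp forms whose constant terms transform under $h(t)$, $t\in\mathbb A^{\times j}$, by

$$\overline{\xi_a(t)}\,|t|^{1-1/k}.\tag{9}$$

By (3), (4) and (8), applied to all translates of $f$, the constant term of $f$ transforms by (9). It remains to prove orthogonality to cusp forms.

Suppose that $f$ pairs nontrivially with a cuspidal representation $\rho$. By Step 1, $\rho$ has the central character of $\theta'^\delta$. Let $v\notin S$ be a place not dividing $a$ at which $\rho_v$ is unramified. Varying the data at $v$ exhibits $\rho_v$ as a quotient of $(\Theta_v\otimes\overline{\omega_{a,v}})_{H(F_v)}$.

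The restriction of $\omega_{a,v}$ to $U(F_v)x_0(F_v)$ is compactly induced from the character $\psi(aX_{11})$ of $U(F_v)$. So the map $\Phi\otimes\bar\phi\mapsto\Phi*\phi$ identifies the Jacquet module of these coinvariants with $(\Theta_v)_{U,\psi(aX_{11})}$.

By (Θ2), the group $y_0(F_v)$ acts trivially on this last module. It is therefore a quotient of the Jacquet module along the roots defining $J$. By (Θ1), $h_2(t)$ acts on it by $|t|^{1+1/n}$ for $t\in F_v^{\times j}$.

By (4), $h(t)$ now acts on the nonzero Jacquet module of $\rho_v$ by (9). Hence $\rho_v\cong\theta'^\delta_v$. After conjugating back by $\delta$, this contradicts Lemma 2. Therefore $f\in\theta'^\delta$.

**Step 3: the primes dividing $a$.** The function $f$ is fixed by $K_v$ for $v\notin S$, $v\nmid a$. For $v\mid a$, let $I_v$ be the pro-$p$ Iwahori subgroup generated by $x(aO_v)$, $y(O_v)$ and $h(1+aO_v)$. The characteristic function of $a^{-1}O_v$ is fixed by $I_v$, and $h(t)$ multiplies it by $(a,t)_2$ for $t\in O_v^\times$. So $f$ has the same two properties.

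The vectors in $\theta'^\delta_v$ with these properties span at most a line. Indeed, an $I_v$-fixed vector in a principal series is determined by its values at $1$ and $w(1)$. These values are detected by the two steps of the Bruhat filtration of the Jacquet module. So $I_v$-fixed vectors inject into the Jacquet module of $\theta'^\delta_v$, on which $h(O_v^\times)$ acts without multiplicities.

One such vector is obtained by averaging the $\delta$-conjugate of the spherical vector over $x(aO_v)$. It has both properties, by (5) and the Iwahori factorization. It is nonzero, because averaging does not change its image in the Jacquet module.

It follows that $f$ is the average of $f_0^\delta$ over $\prod_{v\mid a}x(aO_v)$, for a unique $f_0\in V'$. For $b\in a^{-1}O$ this gives

$$W'_b(f)=W'_b(f_0^\delta)=W'_{(-a)^jb}(f_0).$$

In (8), the integration outside $S$ is a sum of the translates $x_0(\mu/a)^S$ over $\mu\in O/a$. Since $\Phi$ is fixed by $x_2(O_v)$ for $v\notin S$, the $\mu$-th term vanishes unless $b+\mu^2/a\in O$. This proves (7).

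For $b=0$ only $\mu=0$ remains, and $B_{a,0}E=W_aJ$ by (3). Applying this to $gf$ gives (6). ∎

## 4. Separating the places in $S$

The purpose of this section is to avoid all computations at the wild and archimedean places.

For any $a\in F_S^\times$, both $\omega_a$ and $\delta$ make sense over $F_S$. Let $L_a$ be the space of continuous functionals $\ell$ on $V$ with the following property: for all $\Phi\in\Theta^K$ and $\phi\in\mathcal S(F_S)$, there is $R=R_a(\ell;\Phi,\phi)\in V'$ such that

$$W'_0(g^\delta R)=\ell J\big(\iota_2(g)\Phi*\omega_a(g)\phi\big)\qquad\big(g\in\widetilde{SL}_2(F_S)\big).$$

The vector $R$ is unique and is linear in $\ell$. Applying $g$ to $(\Phi,\phi)$ replaces $R$ by $g^\delta R$.

Let $C$ be a continuous functional on $\Theta^K$, let $\ell_i\in L_a$, and let $\ell_i'$ be continuous functionals on $V'$. We write

$$C\sim_a\sum_i\ell_i\otimes\ell_i'\quad\text{if}\quad C(\Phi*\phi)=\sum_i\ell'_i\big(R_a(\ell_i;\Phi,\phi)\big)\ \text{ for all }\Phi,\phi.$$

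This relation is linear. Proposition 3 says that, for squarefree $a\in O$ and $b\in a^{-1}O$,

$$\sum_{\substack{\mu\in O/a\\ b+\mu^2/a\in O}}B_{a,b}\,x_0(\mu/a)^SE\ \sim_a\ W_a\otimes W'_{(-a)^jb}.\tag{10}$$

**Lemma 4.**

1. If $C\sim_a\sum\ell_i\otimes\ell_i'$, then $C=0$ if and only if $\sum\ell_i\otimes\ell_i'=0$.
2. If $C\sim_a\ell\otimes\ell'$ and $\sigma,t\in F_S^{\times j}$, then
$$C\,h_1(\sigma)h_2(t)\ \sim_{a\sigma^2}\ |\sigma|^{1/2-j}|t|^{1/2}\ \ell z(\sigma)\otimes\ell'z(\sigma^jt).$$

*Proof.* (1) The vectors $\Phi*\phi$ span a dense subspace of $\Theta^K$. So $C=0$ if the tensor vanishes.

Conversely, suppose $C=0$, and take $\ell_1,\dots,\ell_q$ linearly independent. The closed span of the tuples $(R_a(\ell_i;\Phi,\phi))_i$ is an invariant subspace of $V'\otimes\mathbb C^q$. Since $V'$ is irreducible and admissible, this subspace is $V'\otimes L$ for some $L\subset\mathbb C^q$.

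If $L$ were proper, some nonzero combination $\ell$ of the $\ell_i$ would have $R_a(\ell;\cdot,\cdot)=0$. Then $\ell J=0$ on $\Theta^K$, which contradicts the density of $J(\Theta^K)$. So $L=\mathbb C^q$, and all the $\ell_i'$ vanish.

(2) By (4) and (5), $Ch_2(t)\sim_a|t|^{1/2}\ell\otimes\ell'z(t)$.

To treat $h_1(\sigma)$, put $\phi^\sigma(p)=|\sigma|^{-1}\phi(p/\sigma)$. The map $\phi\mapsto\phi^\sigma$ intertwines $\omega_{a\sigma^2}$ with $\omega_a$ on $\widetilde{SL}_2(F_S)$, and

$$h_1(\sigma)(\Phi*\phi)=h_1(\sigma)\Phi*\phi^\sigma.$$

Replacing $a$ by $a\sigma^2$ replaces $g^\delta$ by $z(\sigma^j)^{-1}g^\delta z(\sigma^j)$. Also $W_0'z(\sigma^j)=|\sigma|^{j-1/2}W_0'$. The definition of $R$ now shows that $\ell z(\sigma)\in L_{a\sigma^2}$, with

$$R_{a\sigma^2}(\ell z(\sigma);\Phi,\phi)=|\sigma|^{j-1/2}\,z(\sigma^j)^{-1}R_a(\ell;h_1(\sigma)\Phi,\phi^\sigma).$$

This gives the claim. ∎

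## 5. The hyperbolic plane

Let $B=B_T$ for $T=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$.

**Lemma 5.** We have $Bh_0(t)=B$ for $t\in\mathbb A^{\times j}$. If $n=4$, then $Bh_0(t)=\xi_2(t)B$ for all $t\in\mathbb A^\times$.

*Proof.* We use a root exchange, as in [FG2, Le]. Let $D$ be the Fourier coefficient along $H$ for the character $u(X)x_0(p)\mapsto\psi(2X_{12})$, where $X_{22}=0$.

Take the coefficient of $\Phi$ along $X_{11},X_{12}$ for the same character, and expand it along $x_0$. The terms of this expansion are $D(x_2(\nu)\Phi)$ with $\nu\in F$. Integrating over $X_{22}$ gives the absolutely convergent formula

$$B(\Phi)=\int_{\mathbb A}D(x_2(\nu)\Phi)\,d\nu.\tag{11}$$

Next expand $D$ along $y_2$. The nonconstant terms are Whittaker coefficients, so $D$ is invariant under $y_2(\mathbb A)$. At $v\notin S$, it follows that $D$ factors through the Jacquet module $M$ of $\Theta_v$ along the roots $e_1-e_2$, $2e_1$, $-2e_2$. On $M$ it is a Whittaker functional for the Levi subgroup, whose roots are $\pm(e_1+e_2)$.

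Conjugate (Θ1) by $w_2$. It shows that $M$ is irreducible and that its Borel Jacquet module has central character $|t_1|^{1+1/n}|t_2|^{-1+1/n}$. For $t\in F_v^{\times j}$, the element $h_0(t)$ is central in the covering Levi subgroup. It therefore acts on $M$ by $|t|^2$. The change of variable in (11) contributes $|t|^{-2}$, so $Bh_0(t)=B$.

Now let $n=4$. Then $M$ is a direct sum of subspaces $M_d$, for $d\in F_v^\times/F_v^{\times2}$, on which $h_0(t)$ acts by $\xi_d(t)|t|^2$ for all $t\in F_v^\times$. Each $M_d$ is stable under $w_2\iota_0(\widetilde{SL}_2)w_2^{-1}$, which is the metaplectic double cover.

The torus element $h_0(t)h_2(t^2)$ of this double cover acts on the Jacquet module of $M_d$ by

$$\xi_d(t)|t|^{2}|t|^{-3/2}=\xi_d(t)|t|^{1/2}.$$

The module $M_d$ embeds in a finite sum of principal series, so it has finite length and no cuspidal subquotient. Every irreducible subquotient is therefore the even part of $\omega_d$. That representation has a Whittaker functional for $\psi(\pm2\,\cdot)$ only if $d\in2F_v^{\times2}$, since $-1$ is a square. Hence $D$ factors through $M_2$, and (11) gives $Bh_0(t)=\xi_2(t)B$.

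Both assertions thus hold at every $v\notin S$. They also hold for rational $t$. They follow in general from weak approximation and continuity. ∎

Put $A(a)=y_0(a/2)x_0(-1/a)$. For $d\mid a$, a subscript $d$ denotes the product of the components at the places dividing $d$.

**Proposition 6.** Let $a=e\sigma^2\in O$ be squarefree, with $\sigma\in F_S^{\times j}$. With base points $e$ and $(-e)^{j-1}$,

$$\sum_{d\mid a}B\,h_0(-2/a)_d\,A(e)E\ \sim_e\ \ell_a\otimes\ell'_{(-a)^{j-1}}.$$

*Proof.* Take $b=-1/a$ in (10). Matrix multiplication gives $B_{a,-1/a}=BA(a)$. The solutions of $\mu^2\equiv1\pmod a$ correspond to the divisors $d$ of $a$ modulo units, through

$$\mu\equiv-1\pmod d,\qquad\mu\equiv1\pmod{a/d}.$$

At $v\notin S$ we have $A(a)x_0(\mu/a)=y_0(a/2)x_0((\mu-1)/a)$. This lies in $K_v$ if $v\nmid d$. It lies in $h_0(-2/a)K_v$ if $v\mid d$, because

$$y_0(a/2)\,x_0(-2/a)=h_0(-2/a)\,x_0(a/2)\,w_0 .$$

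Hence

$$\sum_{d\mid a}B\,h_0(-2/a)_d\,A(a)_SE\ \sim_a\ W_a\otimes W'_{(-a)^{j-1}}.$$

Compose with $h_1(\sigma^{-1})h_2(\sigma)=h_0(\sigma)^{-1}$. On the left, use $A(a)_Sh_0(\sigma)^{-1}=h_0(\sigma)^{-1}A(e)$ and Lemma 5. On the right, Lemma 4(2) gives

$$|\sigma|^{j}\,W_az(\sigma)^{-1}\otimes W'_{(-a)^{j-1}}z(\sigma^{j-1})^{-1}=\ell_a\otimes\ell'_{(-a)^{j-1}}.\qquad∎$$

## 6. Proofs of the theorems

### Proof of Theorem A

Let $n=4$, fix $e$, and let $a$ range over the squarefree elements of $O\cap eF_S^{\times4}$.

**The modulus.** For $v\mid a$ we have $\xi_{2,v}(-2/a)=\gamma_v(a)$. Proposition 6, Lemma 5 and (2) give

$$r(a)\,BA(e)E\ \sim_e\ \ell_a\otimes\overline{\ell_a}.\tag{12}$$

The functional $BA(e)E$ does not depend on $a$.

If every $\ell_a$ vanishes, set $C_\Psi(e)=0$. Otherwise fix $a_0$ with $\ell_{a_0}\ne0$. By Lemma 4(1), $r(a_0)\neq0$ and

$$\ell_a\otimes\overline{\ell_a}=\frac{r(a)}{r(a_0)}\,\ell_{a_0}\otimes\overline{\ell_{a_0}}.$$

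So for each $a$ there is a scalar $\zeta$ with

$$\ell_a=\zeta\,\ell_{a_0},\qquad|\zeta|^2=r(a)/r(a_0).\tag{13}$$

**The argument.** By Chebotarev's theorem, we may choose a prime $b\in O\cap eF_S^{\times4}$ not dividing $aa_0$. The product formula gives

$$\gamma_b(b)=\gamma_S(e)^{-1}=\prod_{v\mid a_0}\gamma_v(a_0)=1.$$

Thus $r(b)=2$, and $\ell_b\neq0$ by (13).

Apply (10) to the pairs $(a,b)$ and $(b,a)$. In both cases only $\mu=0$ occurs. Write $a=e\sigma^2$ with $\sigma\in F_S^{\times2}$, and put

$$Q_a=|\sigma|^{3/2}B_{b,a}\,E\,h_2(\sigma)^{-1}.$$

On $\Theta^K$ we have $Q_a\,w_{0,S}=|\sigma|^{3/2}B_{a,b}\,E\,h_1(\sigma)^{-1}$. Lemma 4(2) therefore gives

$$Q_a\sim_b W_b\otimes\ell'_{ab^2},\qquad Q_a\,w_{0,S}\sim_e\ell_a\otimes\ell'_{a^2b},\tag{14}$$

with base points $eb^2$ and $e^2b$ for the second factors. The same relations hold for $a_0$.

Put $\kappa=(\frac ab)_4/(\frac{a_0}b)_4$. Since $a/a_0\in F_S^{\times4}$, reciprocity also gives $\kappa=(\frac{-b}a)_4/(\frac{-b}{a_0})_4$. Apply (1) to $-ab^2=a\,(ib)^2$ and to $-a^2b=(-b)\,a^2$, using $\overline{g_4(m,c)}=(\frac mc)_4\,\overline{g_4(c)}$. With Lemma 1, (2) and (13), we obtain

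$$\ell'_{ab^2}=\bar\kappa\,\bar\zeta\ \ell'_{a_0b^2},\qquad \ell'_{a^2b}=\bar\kappa\,\frac{g_4(a)}{g_4(a_0)}\ \ell'_{a_0^2b}.$$

Moreover $\ell'_{a_0^2b}\ne0$, because $\ell_b\ne0$.

The first relation in (14) now gives $Q_a=\bar\kappa\bar\zeta\,Q_{a_0}$. The second, with Lemma 4(1), gives

$$\zeta\,\frac{g_4(a)}{g_4(a_0)}=\bar\zeta.$$

Multiply by $\zeta$ and use (13). Since $|g_4(a)|=|g_4(a_0)|=1$, the result is

$$\zeta^2=\frac{r(a)\,\overline{g_4(a)}}{r(a_0)\,\overline{g_4(a_0)}}.$$

By Lemma 1, the theorem holds on this class with

$$C_\Psi(e)=\tau_4(a_0,\Psi)^2\,g_4(a_0)/r(a_0).$$

Taking $m=1$ shows that $C_\Psi(1)=\tau_4(1,\Psi)^2$. Finally, the product formula gives $r(\pi)=2$ for primes $\pi\in F_S^{\times4}$. ∎

### Proof of Corollary C

By (12) with $e=a$, we have $\ell_a\neq0$ exactly when $r(a)\ne0$ and $BA(a)_SE\neq0$. At every place,

$$A(a)h_2(-1)A(a)^{-1}=y_0(a/2)x_0(-2/a)y_0(a/2)\,h_2(-1)=h_0(-2/a)\,w_0h_2(-1).$$

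Lemma 5 therefore gives

$$BA(a)_SE\,A(a)_S^{-1}=B\prod_{v\in S}\frac12\Big(1+\frac{\gamma_v(a)}{\gamma_v(2)}\big(w_0h_2(-1)\big)_v\Big).$$

Suppose that $r(a)\neq0$. Then $\gamma_v(a)=1$ at every $v\ne\lambda$, and hence also at $\lambda$. So the last functional is the same for all squarefree $a$ with $r(a)\neq0$. It is nonzero, because some $\ell_a$ is nonzero (§2.1). This proves the first assertion.

If $m\equiv1\pmod{\lambda^7}$, then $m\in F_S^{\times4}$. For a prime $\pi\equiv1\pmod{\lambda^3}$ dividing $m$, Gauss's evaluation of the quadratic sum gives $\gamma_\pi(m)=(\frac{-1}\pi)_4(\frac{m/\pi}\pi)_2$. For $m=c_1c_2$ with $c_1,c_2\equiv1\pmod{\lambda^3}$, biquadratic reciprocity then gives

$$\frac{g_4(m)}{g_4(c_1)g_4(c_2)}=\Big(\frac{-1}{c_1}\Big)_4\Big(\frac{c_2}{c_1}\Big)_2=\prod_{\pi\mid c_1}\gamma_\pi(m).$$

Summing over $c_1$ shows that $\sum\overline{g_4(c_1)}\,\overline{g_4(c_2)}=r(m)\,\overline{g_4(m)}$. Now apply Theorem A. ∎

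### Proof of Theorem B

Let $n=3$, fix $e$, and let $a=dd'\in O\cap eF_S^{\times6}$ be squarefree. For $v\mid d$,

$$h_0(-2/a)=(d,-2/d')_{3,v}^2\,h_0(d^{-1})h_0(-2/d')\in(d,4d')_{3,v}\,h_0(d^{-1})K_v.$$

The functional $B$ is invariant under the rational element $h_0(d^{-1})$. So the $d$-th term in Proposition 6 equals $(\frac{d'}d)_3\,C_d$, where

$$C_d=\Big(\frac4d\Big)_3B\,h_0(d^{-1})_S^{-1}A(e)E.$$

We have $(\frac4d)_3=(d,4)_{3,S}^{-1}$. Together with Lemma 5, this shows that $C_d$ depends only on $e$ and on $d$ modulo $F_S^{\times3}$.

By (1) and Lemma 1, $\ell_a=\overline{g_3(a)}\,\ell$ for a nonzero functional $\ell$ depending only on $e$. Proposition 6 becomes

$$\sum_{a=dd'}g_3(a)\Big(\frac{d'}d\Big)_3C_d\ \sim_e\ \ell\otimes\ell'_{a^2}.$$

The Chinese remainder theorem and reciprocity give

$$g_3(a)\Big(\frac{d'}d\Big)_3=g_3(d)g_3(d')\Big(\frac d{d'}\Big)_3\Big(\frac{d'}d\Big)_3^2=(d,d')_{3,S}\,g_3(d)g_3(d').$$

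Fix $\Psi\in\mathcal M_6$. By Lemma 4(1) and Lemma 1, the assignment

$$\sum_{a=dd'}(d,d')_{3,S}\,g_3(d)g_3(d')\,C_d\ \longmapsto\ \tau_6(a^2,\Psi)$$

respects all linear relations as $a$ varies in its class. It therefore extends to a linear form $\Lambda_e$ on the space of functionals on $\Theta^K$.

Choose one base point $e$ in each class modulo $F_S^{\times6}$. For $dd'\in eF_S^{\times6}$, put

$$\beta_\Psi(d,d')=(d,d')_{3,S}\,\Lambda_e(C_d).$$

This proves the formula. Taking $m=1$ gives $\beta_\Psi(1,1)=\tau_6(1,\Psi)$, and the statement for primes follows. ∎

## References

[BH] R. Bröker, J. Hoffstein, *Fourier coefficients of sextic theta series*, Math. Comp. 85 (2016), 1901–1927.

[CFH] G. Chinta, S. Friedberg, J. Hoffstein, *Double Dirichlet series and theta functions*, Springer Proc. Math. 9 (2012), 149–170.

[CO] G. Chinta, O. Offen, *A metaplectic Casselman–Shalika formula for $GL_r$*, Amer. J. Math. 135 (2013).

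[DDHL] C. David, A. Dunn, A. Hamieh, H. Lin, *Quartic Gauss sums over primes and metaplectic theta functions*, arXiv:2306.11875.

[dFDH] A. de Faveri, A. Dunn, J. Hoffstein, *Non-orthogonality of the cubic and quartic large sieves via Rankin–Selberg*, arXiv:2607.07911.

[EP] C. Eckhardt, S. J. Patterson, *On the Fourier coefficients of biquadratic theta series*, Proc. London Math. Soc. 64 (1992).

[Fl] Y. Flicker, *Automorphic forms on covering groups of $GL(2)$*, Invent. Math. 57 (1980).

[FG1] S. Friedberg, D. Ginzburg, *Criteria for the existence of cuspidal theta representations*, Res. Number Theory 2 (2016); arXiv:1507.07413.

[FG2] S. Friedberg, D. Ginzburg, *Descent and theta functions for metaplectic groups*, J. Eur. Math. Soc. 20 (2018); arXiv:1403.3930.

[Ga] F. Gao, *Distinguished theta representations for certain covering groups*, Pacific J. Math. 290 (2017); arXiv:1602.01880.

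[Ho] J. Hoffstein, *Theta functions on the $n$-fold metaplectic cover of $SL(2)$: the function field case*, Invent. Math. 107 (1992).

[KP] D. Kazhdan, S. J. Patterson, *Metaplectic forms*, Publ. Math. IHÉS 59 (1984).

[Le] S. Leslie, *A generalized theta lifting, CAP representations, and Arthur parameters*, Trans. Amer. Math. Soc. 372 (2019); arXiv:1703.02597.

[Mc] P. J. McNamara, *The metaplectic Casselman–Shalika formula*, Trans. Amer. Math. Soc. 368 (2016).

[MW] C. Mœglin, J.-L. Waldspurger, *Spectral Decomposition and Eisenstein Series*, Cambridge University Press, 1995.

[P1] S. J. Patterson, *A cubic analogue of the theta series I, II*, J. Reine Angew. Math. 296 (1977).

[P2] S. J. Patterson, *Whittaker models of generalized theta series*, Progr. Math. 51, Birkhäuser, 1984.

[Su] T. Suzuki, *Some results on the coefficients of the biquadratic theta series*, J. Reine Angew. Math. 340 (1983); *Rankin–Selberg convolutions of generalized theta series*, ibid. 414 (1991).
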